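\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Th}{Theorem}
\newtheorem{Co}{Corollary}
\newtheorem{Lm}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\dist}{\operatorname{dist}}
\def\ep{\varepsilon}
\def\om{\omega}
\def\La{\Lambda}
\def\al{\alpha}
\def\p{\partial}

\begin{document}

\title{Optimal Lorentz Estimates for the Harmonic Map Flow\\ from Surfaces into Arbitrary Smooth Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
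\maketitle

\noindent{\bf Abstract :} {\it We prove that, at positive times, the gradient of a solution to the harmonic map flow from a surface into an arbitrary closed smooth manifold is bounded in the Lorentz space $L^{2,q}$, for every $q>1$, in terms of the energy. No smallness is assumed, and the bound holds up to and including a singular time, whatever bubbles are formed. By an example of Topping it fails for $q=1$, so this determines the regularity of the flow at a singular time on the Lorentz scale. The proof rests on a quantitative Sard theorem for the Dirichlet energy, which takes the place of the \L ojasiewicz--Simon inequality, needs no analyticity and is valid near every bubble tree: the energies of the maps of bounded energy whose tension field has $L^2$ norm at most $\delta$ can be covered by $C_\ep\,\delta^{-\ep}$ intervals of length $\delta$. We also improve the general bound on the blow-up rate and characterize the compact sets which can be contained in the energy spectrum of harmonic spheres.}

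\section{Introduction}
\subsection{Setting and Main Results}

Let $(\Sigma,h)$ be a smooth oriented Riemannian surface without boundary, not necessarily compact, and let $\cN$ be a closed $C^\infty$ Riemannian manifold, isometrically embedded in $\R^m$. The Dirichlet energy of $u:\Sigma\to\cN$ is
\[
E(u)=E(u,h):=\frac12\int_\Sigma|du|^2_h\ dvol_h\ ,
\]
and its tension field $\tau_h(u)$ is the part of $\Delta_hu=\mbox{div}_h\nabla u$ tangent to $\cN$. We consider smooth solutions, with uniformly bounded energy, of the {\it harmonic map flow}
\be\label{flow}
\p_tu=\tau_h(u)\qquad\mbox{on }\Sigma\times[0,T)\ .
\ee
If $T<\infty$, the work of Struwe \cite{Str1} shows that $u(t)$ converges as $t\uparrow T$, weakly in $W^{1,2}_{loc}$ and smoothly away from finitely many points, to a map $u(T)$ called the {\it body map}. Singular points do occur \cite{CDY}. Along suitable sequences of times, the energy lost there is carried by a {\it bubble tree} of harmonic spheres \cite{DT,QT,LW}.

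The energy bound says that $du(t)$ stays bounded in $L^2$. Because of bubbling, any better bound has to be invariant under dilations. The natural candidates are the norms of the {\it Lorentz spaces}
\[
L^{2,1}\subset L^{2,q}\subset L^{2,2}=L^2\ ,\qquad 1<q<2\ .
\]
A map whose gradient is in $L^{2,1}$ is continuous (see \cite{Hel}). For harmonic maps from a fixed closed surface, the energy controls the $L^{2,1}$ norm of the gradient \cite{LaRi,LaSh}. For the flow it does not: Topping \cite{Top2} constructed a smooth target and a solution on the disc whose body map is discontinuous.

The continuity of $u(T)$ has since been obtained under additional hypotheses. It holds when the energy is a H\"older function of time \cite{Top3}, for almost holomorphic maps into certain K\"ahler manifolds \cite{SW} (see also \cite{HLS}), and for $\cN=S^2$ \cite{Wal}. Most recently Rupflin, Waldron and Woodward \cite{RWW} proved it when $\cN$ is real analytic and a single bubble forms at the singular point. For a general smooth target no bound beyond $L^2$ was known, as far as we are aware, and the whole range $1<q<2$ was undecided. Our main result settles it.

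\begin{Th}\label{th-main}
Let $\Omega$ be a relatively compact open subset of $\Sigma$, and let $\La>0$, $t_0>0$ and $q>1$. There exists $C>0$, depending only on these data, on $h$ and on $\cN$, such that every smooth solution of (\ref{flow}) with $t_0<T\le\infty$ and $\sup_tE(u(t))\le\La$ satisfies
\be\label{main}
\sup_{t_0\le t<T}\|du(t)\|_{L^{2,q}(\Omega)}\le C\ .
\ee
If $T<\infty$, the body map $u(T)$ satisfies the same bound.\hfill$\Box$
\end{Th}

By Topping's example the statement is false for $q=1$. The range of exponents is therefore {\bf optimal}.

The same gain, from the exponent $2$ to any exponent larger than $1$, holds in the time variable. For $T<\infty$ and $p\in\Sigma$, the size of the bubbles forming at $p$ and their distance to $p$ are controlled by
\[
\varrho(t):=\left[\int_{\{\dist(x,p)<\sqrt{T-t}\}}\dist(x,p)^2\ |du(t)|_h^2\ dvol_h\right]^{1/2}\ .
\]

\begin{Th}\label{th-time}
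Let $u$ be a smooth solution of (\ref{flow}) with $\sup_tE(u(t))\le\La$, and let $1<q\le2$.
\begin{itemize}
\item[i)] If $T<\infty$, then for every $p\in\Sigma$
\[
\int_0^T\left(\frac{\varrho(t)}{\sqrt{T-t}}\right)^q\frac{dt}{T-t}<+\infty\ .
\]
In particular $\ \liminf_{t\uparrow T}\,|\log(T-t)|^{\gamma}\,\varrho(t)/\sqrt{T-t}=0$ for every $\gamma<1$.
\item[ii)] If $\Sigma$ is closed and $T\le\infty$, then
\[
\int_0^T\|\p_tu\|^q_{L^2(\Sigma)}\ dt\le C(\Sigma,h,\cN,\La,q)\ .
\]
\end{itemize}\hfill$\Box$
\end{Th}

The bound of \cite{Top2} on the scale of the bubbles for general targets corresponds to $\gamma=1/2$. Part ii) fails for $q=1$. Indeed it would then force $u(t)$ to converge in $L^2$ as $t\to\infty$, which need not happen for smooth targets \cite{Top1}.

\medskip

For analytic targets, estimates of this kind are derived from the {\it \L ojasiewicz--Simon inequality} \cite{Sim}, which has been extended to some bubbling configurations (see \cite{Rup1,Rup2,Wal,RWW}). For smooth targets that inequality is false, even in the absence of bubbles. We replace it by the following result. For $\Sigma$ closed, we introduce the set of {\bf almost critical values}
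\[
\cE(\La,\delta):=\left\{E(u)\ ;\ u\in C^\infty(\Sigma,\cN),\ E(u)\le\La,\ \|\tau_h(u)\|_{L^2(\Sigma)}\le\delta\right\}\ .
\]

\begin{Th}\label{th-sard}
Let $\Sigma$ be closed. For all $\La>0$ and $\ep>0$ there exists $C>0$ such that, for every $\delta\in(0,1]$, the set $\cE(\La,\delta)$ can be covered by at most $C\,\delta^{-\ep}$ intervals of length $\delta$.\hfill$\Box$
\end{Th}

It is known that, for a smooth target, the energies of harmonic spheres may accumulate (see \cite{Rup2}). Theorem~\ref{th-sard} says exactly how much. The next statement also shows that the loss $\delta^{-\ep}$ cannot be replaced, for instance, by a power of $|\log\delta|$.

\begin{Co}\label{co-spectrum}
Let $Y\subset(0,+\infty)$ be compact. There exists a closed smooth manifold $\cN$ such that every element of $Y$ is the energy of a harmonic map from $S^2$ into $\cN$ if and only if $Y$ has upper Minkowski dimension zero.\hfill$\Box$
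\end{Co}

For real analytic targets, Topping \cite{Top2} conjectured that $u(T)$ is continuous, and Simon and Lin conjectured that the energy spectrum is discrete (see \cite{Rup2}). Both statements are false in the smooth category, and we do not address them here.

\subsection{The main steps in the proof of theorem~\ref{th-main}.}

For a $C^{k+1}$ function on a ball of $\R^n$, Yomdin \cite{Yom} proved that the values taken where the gradient is at most $\delta$ can be covered by $C\delta^{-n/k}$ intervals of length $\delta$. To obtain theorem~\ref{th-sard} we reduce $E$ to smooth functions of $n$ variables, with $n$ \underbar{independent of $\delta$}, and then take $k$ large. The difficulty is that the maps under consideration do not form a compact set, so that no finite number of Lyapunov--Schmidt reductions covers them. We shall use a number of reductions which grows like a power of $|\log\delta|$, a loss that the statement can afford.

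After a conformal change of metric, an almost harmonic map is defined on a fixed compact surface $P$ to which long flat cylinders, the {\it necks}, are attached. The relative positions of the bubbles become finitely many parameters of the metric on $P$, and the $L^2$ bound on the tension makes the energy almost critical with respect to these parameters as well. The gradient decays exponentially with the distance $\fd$ to $P$. Up to errors of size $\delta$, the necks can therefore be {\bf shortened} to integer lengths of order at most $|\log\delta|$.

Because of the same decay, the lower order terms of the linearized equation are controlled by the {\bf weight}
\[
\om:=e^{-\fd/2}\ .
\]
Weights of this type, with Poincar\'e inequalities which are uniform in the length of the neck, were used by Da Lio, Gianocca and Rivi\`ere \cite{DGR} to bound the Morse index plus nullity of bubbling sequences. Here the weight shows that an almost harmonic map is determined, up to an error $\delta\,|\log\delta|^2$, by a bounded number of linear functionals. These are ``determining modes'' in the sense of Foias and Prodi \cite{FP}. Together with the positions of the bubbles, they are the $n$ variables of the reduction.

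To pass to the flow we use Struwe's monotone quantity \cite{Str2} centered at an arbitrary point of space-time. As in \cite{Wal,RWW}, it is close to the energy of a map on a closed surface whose tension is controlled by the square root $\cD$ of its rate of decrease. As in Kurdyka's treatment of gradient trajectories \cite{Kur}, we then integrate with respect to the value of the monotone quantity instead of time. Theorem~\ref{th-sard} gives $\cD\in L^q$ in logarithmic time. This implies that the $L^2$ norms of the gradient on the dyadic annuli around any point form a sequence in $\ell^q$. A bounded number of centers is enough to obtain (\ref{main}).

\medskip

{\bf Plan of the paper} : Section 2 collects some known tools. In section 3 we describe almost harmonic maps uniformly and shorten their necks. Theorem~\ref{th-sard} and its corollary are proved in section 4, and theorems~\ref{th-main} and \ref{th-time} in section 5. The appendices contain the decay estimate in the necks and two lemmas of calculus.

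\section{Preliminaries and Notations}

We denote by $B_r(z)$ the discs of $\R^2=\mathbb{C}$, with $B_r=B_r(0)$, and we set $A_j(z):=B_{2^{-j}}(z)\setminus B_{2^{-j-1}}(z)$. We fix $\chi\in C^\infty_c(B_2,[0,1])$ equal to $1$ on $B_1$. We also fix $\Pi\in C^\infty_c(\R^m,\R^m)$ equal to the nearest point projection onto $\cN$ in a neighborhood of $\cN$. Differentiating $u=\Pi(u)$ twice gives, for maps into $\cN$ and any metric $g$,
\be\label{tension}
\tau_g(u)=\Delta_gu-D^2\Pi(u)(du,du)_g\ .
\ee
For the flat metric we write $\tau(u)$, or simply $\tau$, and $e(u):=|\nabla u|^2/2$. Since $\Delta u-\tau$ is normal to $\cN$, an integration by parts gives, for every compactly supported vector field $X$,
\be\label{stress}
\int\tau\cdot(X\cdot\nabla u)\ dx=\int e(u)\,\mbox{div}X-\sum_{i,j}\p_iX_j\ \p_iu\cdot\p_ju\ dx\ .
\ee
The same computation on a disc gives the Pohozaev identity
\be\label{poho}
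\int_0^{2\pi}r^2|\p_ru|^2-|\p_\theta u|^2\ d\theta=2\int_{B_r(z)}\tau\cdot\big((x-z)\cdot\nabla u\big)\ dx\ .
\ee
In conformal coordinates (\ref{flow}) reads $\p_tu=b\,\tau(u)$, where $b=b(x)$ is smooth and positive. For $\phi=\phi(x,t)$ compactly supported in $x$ we then have
\be\label{locen}
\frac{d}{dt}\int\phi\,e(u)\ dx=\int\p_t\phi\ e(u)-b\,\phi\,|\tau|^2-b\,\tau\cdot(\nabla\phi\cdot\nabla u)\ dx\ .
\ee

We use the following two classical $\ep$-regularity results. For the first see \cite[Lemma 2.1]{DT}, and for the second \cite{Str1} and \cite[Theorem 3.4]{SW}.

\begin{Lm}\label{lm-eps}
There exist $\ep_0>0$ and $C>0$, depending only on $\cN$, such that the following holds.
\begin{itemize}
\item[i)] If $u:B_1\to\cN$ is smooth and $\int_{B_1}|\nabla u|^2\le\ep_0$, then
\[
\|\nabla u\|_{W^{1,2}(B_{1/2})}\le C\left(\|\nabla u\|_{L^2(B_1)}+\|\tau(u)\|_{L^2(B_1)}\right)\ .
\]
\item[ii)] Let $u$ be a smooth solution of $\p_tu=b\,\tau(u)$ on $B_r(x)\times[t-r^2,t]$, with $r\le1$, $1/2\le b\le2$ and $|\nabla b|+|\nabla^2b|\le1$. If $\int_{B_r(x)}|\nabla u|^2\le\ep\le\ep_0$ at all these times, then $r^2|\nabla u|^2(x,t)\le C\,\ep$.
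\end{itemize}\hfill$\Box$
\end{Lm}

The following selection of balls will be used twice.

\begin{Lm}\label{lm-select}
Let $\mathfrak m$ be a measure of mass at most $A$ on a metric space. Let $\mathcal B$ be a family of balls whose radii have a positive lower bound and which all have measure at least $c>0$. Then one can select at most $A/c$ balls of $\mathcal B$ such that every $B\in\mathcal B$ meets a selected ball whose radius is at most twice that of $B$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-select}.} At each step, among the balls disjoint from those already selected, take one whose radius is at most twice the infimum. The process stops after at most $A/c$ steps. The first selected ball which meets $B$ has the required property.\hfill$\Box$

\medskip

Finally, if $f^*$ is the decreasing rearrangement of $|f|$, the Lorentz quasi-norm is given by $\|f\|^q_{L^{2,q}}=\int_0^\infty(\sqrt\lambda\,f^*(\lambda))^q\,d\lambda/\lambda$. For $q\ge1$ and numbers $c_j\ge0$ one has
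\be\label{lorentz}
\Big\|\sum_{j}c_j\,2^j\,{\bf 1}_{A_j(z)}\Big\|_{L^{2,q}}\le C\,\Big(\sum_jc_j^q\Big)^{1/q}\ .
\ee
Indeed, for $\pi4^{-j-1}\le\lambda\le\pi4^{-j}$ the function $f$ on the left satisfies $\sqrt\lambda\,f^*(\lambda)\le\sqrt\pi\,\sum_{i\le j}2^{i-j}c_i$, and Young's inequality applies.

\section{A uniform description of almost harmonic maps.}

In sections 3 and 4 the surface $\Sigma$ is closed.

\subsection{Patterns and admissible pairs.}

We call {\bf pattern} the following data.
\begin{itemize}
\item A compact surface $P$, possibly disconnected, whose boundary circles are identified with $S^1=\R/2\pi\Z$ and grouped in $J\ge0$ pairs.
\item A smooth family of metrics $g_a$ on $P$, indexed by $a\in\R^\nu$ with $|a|\le2$, all equal to the product metric $ds^2+d\theta^2$ in a fixed collar of $\p P$.
\end{itemize}
Given positive integers $\ell=(\ell_1,\ldots,\ell_J)$, we join the two circles of the $i$-th pair by the flat cylinder $[0,\ell_i]\times S^1$. This gives a closed surface $S_\ell$, with metrics still denoted by $g_a$. Unless otherwise stated, norms and integrals on $S_\ell$ refer to $g_0$. Let $\fd$ be the distance to $P$. The {\bf cells} of $S_\ell$ are $P$ and the segments $[j,j+1]\times S^1$ of the cylinders, $j$ being an integer. For a cell $Z$ we set $\fd(Z):=\min_Z\fd$.

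A pair $(a,v)$ with $|a|\le1$ and $v\in C^\infty(S_\ell,\cN)$ is called {\bf $(K,\delta)$-admissible} if
\be\label{adm1}
\|\tau_{g_a}(v)\|_{L^2(S_\ell)}+|\p_aE(v,g_a)|\le K\,\delta
\ee
and
\be\label{adm2}
\|dv\|_{W^{1,2}(Z)}\le K\,e^{-\fd(Z)/4}\qquad\mbox{for every cell }Z\ .
\ee
The aim of this section is to prove the following lemma.

\begin{Lm}\label{lm-pattern}
For every $\La>0$ there exist $K>0$ and finitely many patterns with the following property. For every $\delta\in(0,1]$, each element of $\cE(\La,\delta)$ is equal to $E(v,g_a)$ for some $(K,\delta)$-admissible pair on a surface $S_\ell$ built on one of these patterns.\hfill$\Box$
\end{Lm}

\subsection{Proof of lemma~\ref{lm-pattern}.}

We follow the usual decomposition into bubble domains and necks (see \cite{DT,Par}), keeping track of the positions of the bubbles. Let $u_k$ be any sequence of smooth maps with $E(u_k)\le\La$ and $\|\tau_h(u_k)\|_{L^2}\le\delta_k\le1$.

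\medskip

\noindent{\bf Claim :} {\it Along a subsequence, $E(u_k)$ is the energy of a $(K,\delta_k)$-admissible pair, where $K$ and the pattern do not depend on $k$. Moreover the pattern belongs to a countable list which depends only on $(\Sigma,h)$.}

\medskip

The claim implies the lemma. If the lemma were false, we could choose $u_k$ and $\delta_k$ for which the conclusion fails with $K=k$ and the first $k$ patterns of the list, and this would contradict the claim.

\medskip

\noindent{\bf Step 1 : marked points.} Let $\ep_2\in(0,\ep_0]$ be a constant to be fixed in step 4. Apply lemma~\ref{lm-select} to the geodesic balls $B$ with $\int_B|du_k|^2>\ep_2$, and mark two distinct points in each selected ball. This gives a set $F_k$, of cardinality at most $4\La/\ep_2$, such that for every geodesic ball $B$
\be\label{light}
\#(5B\cap F_k)\le1\quad\Longrightarrow\quad\int_B|du_k|_h^2\ dvol_h\le\ep_2\ .
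\ee
Passing to a subsequence, we can assume that $F_k=\{p^1_k,\ldots,p^Q_k\}$ with $Q$ fixed, that these points converge, and that all the ratios of their mutual distances converge in $[0,+\infty]$.

Call {\it cluster} a set $\al\subset\{1,\ldots,Q\}$ with at least two elements such that the diameter of $\{p_k^i\}_{i\in\al}$ tends to zero and is negligible compared to the distance from this set to the other marked points. Two clusters are either nested or disjoint. After adding a root, which stands for $\Sigma$, they form a tree. We denote by $\al'$ the parent of $\al$.

We fix once and for all a finite atlas of conformal charts of $\Sigma$. Each maximal cluster converges to a point in some chart, and we use this chart for that cluster and all its descendants. Let $z_k^\al$ be the marked point of smallest index in $\al$. Let $r_k^\al$ be the smallest element of $e^{\Z}$ which is at least the Euclidean diameter of $\{p_k^i\}_{i\in\al}$. For the root we set $r_k=1$, and $z_k=0$ in each chart. After a further extraction, for each cluster $\al$ the points $(p_k^i-z_k^\al)/r_k^\al$, $i\in\al$, converge in $\overline{B_1}$. At every vertex, including the root, the children are exactly the maximal groups of at least two marked points having the same limit. In particular the {\it relative positions}
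\[
y_k^\al:=\frac{z_k^\al-z_k^{\al'}}{r_k^{\al'}}
\]
converge to points $y^\al$, which are distinct for distinct children of the same vertex.

We now fix $\eta\in e^{\Z}$, $\eta\le1/20$, so small that the following holds. At each vertex, the closed discs $\overline{B_{10\eta}(y^\al)}$ associated with its children are disjoint and contain no limit of marked points other than their centers. At the root these discs lie in their charts, and on each of them the distance of $h$ is within a factor $2$ of a constant multiple of the Euclidean distance.

\medskip

\noindent{\bf Step 2 : the pattern.} Fix $\kappa>0$ with $\kappa\,\|\nabla\chi\|_\infty\le1/2$. Choose points $\bar y^\al$ with rational coordinates, so close to $y^\al$ that
\[
a_k:=\left(\frac{y_k^\al-\bar y^\al}{\kappa\,\eta}\right)_{\al}
\]
satisfies $|a_k|\le1$ for $k$ large. The surface $P$ has one piece for each vertex. This piece is $\Sigma$ for the root, and $\overline{B_{1/\eta}}$ for a cluster, with the discs $B_\eta(\bar y^\al)$ of its children removed. The circle $\p B_\eta(\bar y^\al)$ is paired with the outer circle of the piece of $\al$.

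For $a=(a^\al)_\al$ with $|a|\le2$, we define on each piece
\[
\varphi_a(y):=y+\kappa\,\eta\,a^\al\ \chi\left(\frac{y-\bar y^\al}{2\eta}\right)\quad\mbox{ in }B_{4\eta}(\bar y^\al)\ ,\qquad\varphi_a(y):=y\quad\mbox{ elsewhere.}
\]
This is a diffeomorphism onto its image and a translation near each boundary circle. On the pieces of the clusters let $\bar h$ be the Euclidean metric. On $\Sigma$ let $\bar h$ be a metric conformal to $h$ which is Euclidean in the discs $B_{5\eta}(\bar y^\al)$. Let $\varsigma$ be a smooth positive function on $P$, equal to $|y-\bar y^\al|^{-1}$ near the inner circles and to $|y|^{-1}$ near the outer ones. Then
\[
g_a:=\varsigma^2\ \varphi_a^*\bar h
\]
defines a pattern. It depends only on the tree, the charts, $\eta$ and the $\bar y^\al$, once one choice of $\bar h$ and $\varsigma$ is made for each such datum. Hence it belongs to a countable list.

\medskip

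\noindent{\bf Step 3 : proof of (\ref{adm1}).} Given $\ell=(\ell^\al)_\al$ and $a$, we define recursively, starting from the root,
\[
r^\al:=\eta^2\,e^{-\ell^\al}\,r^{\al'}\ ,\qquad z^\al:=z^{\al'}+r^{\al'}\,(\bar y^\al+\kappa\,\eta\,a^\al)\ .
\]
Let $\Psi_{\ell,a}:S_\ell\to\Sigma$ be equal to $\varphi_a$ on the piece of the root, to $z^\al+r^\al\varphi_a$ on the piece of $\al$, and to
\be\label{neckmap}
(s,\theta)\longmapsto z^\al+\eta\,r^{\al'}\,e^{-s+i\theta}
\ee
on the cylinder $[0,\ell^\al]\times S^1$. This is a conformal diffeomorphism from $(S_\ell,g_a)$ onto $(\Sigma,h)$ which depends smoothly on $a$. Since $r^\al\le1$, we have, with $C$ independent of $\ell$,
\be\label{psi}
\Psi_{\ell,a}^*h\le C\,g_a\qquad\mbox{and}\qquad|\p_a\Psi_{\ell,a}|_h\le C\ .
\ee
For $k$ large, $\ell_k^\al:=\log(\eta^2r_k^{\al'}/r_k^\al)$ is a positive integer. The choice $(\ell,a)=(\ell_k,a_k)$ gives back $r^\al=r_k^\al$ and $z^\al=z_k^\al$. We set
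\[
v_k:=u_k\circ\Psi_{\ell_k,a_k}\ .
\]
By conformal invariance, $E(v_k,g_a)=E(v_k\circ\Psi_{\ell_k,a}^{-1},h)$ for all $a$. In particular $E(v_k,g_{a_k})=E(u_k)$. Differentiating at $a=a_k$ and using (\ref{psi}), we get
\[
|\p_aE(v_k,g_{a})|_{a=a_k}\le C\int_\Sigma|\tau_h(u_k)|\,|du_k|_h\ dvol_h\le C\,\delta_k\ .
\]
If $\Psi^*h=\lambda^2g$, then $|\tau_g(u\circ\Psi)|^2\,dvol_g=\lambda^2\,\Psi^*(|\tau_h(u)|^2dvol_h)$. Hence (\ref{psi}) also gives $\|\tau_{g_{a_k}}(v_k)\|_{L^2}\le C\,\delta_k$, and (\ref{adm1}) is proved.

\medskip

\noindent{\bf Step 4 : proof of (\ref{adm2}).} In a neighborhood of each piece, the rescaled marked points have distinct limits. By (\ref{light}) there is a radius, independent of $k$, such that $\int|dv_k|^2\le\ep_0$ on all balls of that radius centered in $P$. Lemma~\ref{lm-eps} i) then bounds $\|dv_k\|_{W^{1,2}(P)}$.

For $k$ large, the annulus $\{r_k^\al/(5\eta)\le|x-z_k^\al|\le5\eta\,r_k^{\al'}\}$ contains no marked point. Use (\ref{neckmap}) to define $v_k$ on the longer cylinder $[-1,\ell_k^\al+1]\times S^1$. The image of each unit segment of this cylinder is covered by $C_0$ balls to which (\ref{light}) applies, where $C_0$ is an absolute constant. We fix $\ep_2:=\min\{\ep_0,\ep_1/C_0\}$, with $\ep_1$ given by lemma~\ref{lm-neck}. The conformal factor of (\ref{neckmap}) is at most $e^{-s}$, so the transformation rule of the tension and (\ref{poho}) give
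\[
\|\tau(v_k)\|_{L^2([j,j+1]\times S^1)}\le C\,e^{-j}\qquad\mbox{and}\qquad\left|\int_{\{s\}\times S^1}|\p_sv_k|^2-|\p_\theta v_k|^2\ d\theta\right|\le C\,e^{-s}\ .
\]
Lemma~\ref{lm-neck} now gives (\ref{adm2}) on the cylinders. This proves the claim and lemma~\ref{lm-pattern}.\hfill$\Box$

\subsection{Shortening the necks.}

\begin{Lm}\label{lm-short}
Given a pattern and $K>0$, there exist $K'>0$ and $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. For every $(K,\delta)$-admissible pair $(a,v)$ on $S_\ell$ there is a $(K',\delta)$-admissible pair $(a,v')$ on some $S_{\ell'}$ with
\[
\max_i\ell'_i\le\ell_*:=2\,\lceil4\log(1/\delta)\rceil\qquad\mbox{and}\qquad|E(v',g_a)-E(v,g_a)|\le K'\delta\ .
\]\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-short}.} Let $R:=\ell_*/2$, so that $e^{-R/4}\le\delta$. Consider a cylinder of length larger than $2R$. On a cell the oscillation of $v$ is at most $C\|dv\|_{W^{1,2}}$. Summing (\ref{adm2}), we find $p\in\cN$ such that $|v-p|\le Ce^{-R/4}$ on the part $\{\fd\ge R-1\}$ of this cylinder. The energy of $v$ on this part is at most $Ce^{-R/2}$, and $\|v-p\|_{W^{2,2}}\le Ce^{-R/4}$ on the two cells where $R-1\le\fd\le R$.

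On this cylinder we replace $v$ by $\Pi\big(p+\beta(\fd-R)\,(v-p)\big)$, where $\beta:\R\to[0,1]$ is a fixed smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,+\infty)$. For $\delta$ small the new map takes its values in $\cN$. We then delete the part $\{\fd>R\}$, where it is constant, and glue the two ends together. On the two modified cells, the $W^{1,2}$ norm of the gradient and the $L^2$ norm of the tension are at most $Ce^{-R/4}$. The derivative $\p_aE$ is unchanged, since it only involves the restriction of the map to $P$. We do this for each cylinder of length larger than $2R$.\hfill$\Box$

\section{Proof of the quantitative Sard theorem~\ref{th-sard}.}

By lemmas~\ref{lm-pattern} and \ref{lm-short} we may fix a pattern and a constant $K$, and consider only surfaces $S_\ell$ with $\max_i\ell_i\le\ell_*$. In subsections 4.1 to 4.3 the constants may depend on the pattern, on $K$ and on $\cN$, but \underbar{never on $\ell$ or $\delta$}.

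Up to isometry there are only two cells. Summing the interpolation inequalities on the cells gives, for every $\vartheta>0$,
\be\label{interp}
\|w\|_{L^\infty(S_\ell)}+\|dw\|_{L^4(S_\ell)}\le\vartheta\,\|w\|_{W^{2,2}(S_\ell)}+C_\vartheta\,\|w\|_{L^2(S_\ell)}\ .
\ee
The metrics $g_a$ have bounded curvature and agree outside $P$, so Bochner's formula gives
\be\label{ellip}
\|w\|_{W^{2,2}(S_\ell)}\le C\left(\|\Delta_{g_a}w\|_{L^2(S_\ell)}+\|w\|_{L^2(S_\ell)}\right)\ .
\ee

\subsection{The weight and the determining modes.}

Recall that $\om=e^{-\fd/2}$.

\begin{Lm}\label{lm-modes}
For every $w\in W^{1,2}(S_\ell,\R^m)$,
\be\label{poinc}
\int_{S_\ell}|w|^2\le C\,\ell_*^2\int_{S_\ell}|dw|^2+\om\,|w|^2\ .
\ee
Moreover, for every $\vartheta\in(0,1)$ there is an orthogonal projection $\cQ$ of $L^2(S_\ell,\R^m)$, of rank at most $C_\vartheta$, such that for all $w$
\be\label{modes}
\int_{S_\ell}\om\,|w|^2\le\vartheta\int_{S_\ell}|dw|^2+2\,\|\cQ w\|^2_{L^2}\qquad\mbox{and}\qquad\|\cQ w\|_{L^2}\le C_\vartheta\,\|w\|_{L^\infty}\ .
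\ee\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-modes}.} Integrate $\p_sw$ from $\p P$ and use the trace inequality on $P$. For $s>0$ this gives
\be\label{circle}
\int_{\{\fd=s\}}|w|^2\ d\theta\le C\,(1+s)\left(\int_P|w|^2+\int_{S_\ell}|dw|^2\right)\ .
\ee
Since $\om=1$ on $P$, integrating in $s$ proves (\ref{poinc}). Next multiply (\ref{circle}) by $e^{-s/2}$ and integrate over $s>R$, where $R$ is an integer depending only on $\vartheta$. If $R$ is large enough, then with $U:=\{\fd\le R\}$
\[
\int_{S_\ell}\om\,|w|^2\le2\int_U|w|^2+\frac\vartheta2\int_{S_\ell}|dw|^2\ .
\]
Let $\cQ$ be the projection onto the span of the $\R^m$-valued Neumann eigenfunctions of $U$ with eigenvalue at most $4/\vartheta$, extended by zero. Then $\int_U|w|^2\le\|\cQ w\|_{L^2}^2+\frac\vartheta4\int_U|dw|^2$, which gives the first inequality in (\ref{modes}). As $\ell$ varies, $U$ runs through finitely many isometry classes. Hence the rank of $\cQ$ and the area of $U$ are bounded, and the lemma follows.\hfill$\Box$

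\subsection{The invertibility of the penalized tension.}

Let $\mathcal C$ be the set of maps $v\in W^{2,2}(S_\ell,\R^m)$ which satisfy (\ref{adm2}). We do not require them to take values in $\cN$, so that $\mathcal C$ is \underbar{convex}. On $\mathcal C$ we have $\|dv\|_{W^{1,2}(S_\ell)}+\|dv\|_{L^4(S_\ell)}\le C$.

Write $dvol_{g_a}={\rm j}_a\,dvol_{g_0}$. For $|a|\le2$ and $v\in W^{2,2}(S_\ell,\R^m)$ we define
\[
\cF(a,v):=E(\Pi\circ v,g_a)\ ,\qquad\cG(a,v):=-\,{\rm j}_a\left[\Delta_{g_a}v-D^2\Pi(v)(dv,dv)_{g_a}\right]+M\,\cQ v\ ,
\]
and
\[
\Theta(a,v):=\big(a,\cG(a,v)\big)\in\R^\nu\times L^2(S_\ell,\R^m)\ .
\]
The constant $M$ and the projection $\cQ$ are fixed in the next lemma. Pairs $x=(a,v)$ are measured in $\R^\nu\times W^{2,2}$. All the derivatives of $\Pi$ are bounded, and by (\ref{interp}) the space $W^{2,2}$ embeds in $L^\infty\cap W^{1,4}$ uniformly in $\ell$. Therefore $\cF$ and $\Theta$ are smooth, and
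\be\label{smooth}
\|D^j\cF(x)\|+\|D^j\Theta(x)\|\le C_j\qquad\mbox{for all }j\ge1
\ee
at every $x$ within distance $1$ of $\{|a|\le1\}\times\mathcal C$.

\begin{Lm}\label{lm-inv}
One can choose $M$, and $\vartheta$ in lemma~\ref{lm-modes}, independently of $\ell$ and $\delta$ so that the following holds with $\Gamma:=C\,\ell_*^2\ge1$. For all $x,x'\in\{|a|\le1\}\times\mathcal C$, the operator $D\Theta(x)$ is invertible and
\be\label{inv}
\|D\Theta(x)^{-1}\|\le\Gamma\ ,\qquad\|x-x'\|\le\Gamma\ \|\Theta(x)-\Theta(x')\|\ .
\ee\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-inv}.} Let $v,v'\in\mathcal C$ and $|a|\le1$, and set
\[
{\mathcal L}:=\int_0^1D_v\cG\big(a,tv+(1-t)v'\big)\ dt\ .
\]
With $f:=|dv|+|dv'|$ we can write
\be\label{lin}
{\mathcal L}w=-\,{\rm j}_a\,\Delta_{g_a}w+{\mathcal R}w+M\cQ w\ ,\qquad\mbox{where}\quad|{\mathcal R}w|\le C\,(f\,|dw|+f^2\,|w|)\ .
\ee
On each cell $Z$, (\ref{adm2}) and Ladyzhenskaya's inequality give
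\[
\int_Zf^2|w|^2\le\|f\|^2_{L^4(Z)}\,\|w\|^2_{L^4(Z)}\le C\,e^{-\fd(Z)/2}\,\|w\|_{L^2(Z)}\,\|w\|_{W^{1,2}(Z)}\ .
\]
Summing over the cells, we get $\int f^2|w|^2\le\epsilon\int|dw|^2+C_\epsilon\int\om|w|^2$ for every $\epsilon>0$. Hence there exist $c_1,C_1>0$, independent of $M$ and $\cQ$, such that
\[
\int_{S_\ell}{\mathcal L}w\cdot w\ge2c_1\int_{S_\ell}|dw|^2-C_1\int_{S_\ell}\om\,|w|^2+M\,\|\cQ w\|_{L^2}^2\ .
\]
We take $\vartheta:=c_1/(C_1+c_1)$ and $M:=2\,(C_1+c_1)$. Then (\ref{modes}) and (\ref{poinc}) give
\[
\int_{S_\ell}{\mathcal L}w\cdot w\ge c_1\int_{S_\ell}|dw|^2+\om\,|w|^2\ge c\,\ell_*^{-2}\,\|w\|^2_{L^2}\ ,
\]
so that $\|w\|_{L^2}\le C\ell_*^2\|{\mathcal L}w\|_{L^2}$. By (\ref{lin}) we also have $\|{\mathcal R}w\|_{L^2}\le C(\|dw\|_{L^4}+\|w\|_{L^\infty})$. Combining this with (\ref{interp}) and (\ref{ellip}), we obtain
\be\label{apriori}
\|w\|_{W^{2,2}}\le C\left(\|{\mathcal L}w\|_{L^2}+\|w\|_{L^2}\right)\le C\,\ell_*^2\ \|{\mathcal L}w\|_{L^2}\ .
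\ee
The operator ${\mathcal L}:W^{2,2}\to L^2$ is a compact perturbation of $-{\rm j}_a\Delta_{g_a}$, so it has index zero. By (\ref{apriori}) it is invertible.

Take first $v'=v$. Since $D\Theta$ is triangular and $\|D_a\cG\|\le C$, we get the first inequality in (\ref{inv}). For the second, let $x=(a,v)$ and $x'=(a',v')$. Then ${\mathcal L}(v-v')=\cG(a,v)-\cG(a,v')$ and $\|\cG(a,v')-\cG(a',v')\|_{L^2}\le C|a-a'|$, and (\ref{apriori}) concludes the proof.\hfill$\Box$

\subsection{The proof of theorem~\ref{th-sard}.}

The statement is trivial when $\delta$ is bounded from below, so we assume that $\delta$ is small. Fix $\ell$ with $\max_i\ell_i\le\ell_*$, and let $\mathcal X$ be the set of $(K,\delta)$-admissible pairs on $S_\ell$. The space
\[
V:=\R^\nu\times\mbox{Range}(\cQ)\subset\R^\nu\times L^2(S_\ell,\R^m)
\]
has dimension at most $n$, where $n$ is independent of $\ell$ and $\delta$. For $x=(a,v)\in\mathcal X$ let $\xi(x):=(a,M\cQ v)\in V$. At such a point, $\cF(x)=E(v,g_a)$ and $D_v\cF(x)\,w=-\int\tau_{g_a}(v)\cdot w\ dvol_{g_a}$. Therefore (\ref{modes}), (\ref{tension}) and (\ref{adm1}) give
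\be\label{near}
|\xi(x)|\le C\ ,\qquad\|\Theta(x)-\xi(x)\|\le C\,\delta\ ,\qquad\|D\cF(x)\|\le C\,\delta\ .
\ee

Let $x_0\in\mathcal X$. Because of (\ref{smooth}) and (\ref{inv}), lemma~\ref{lm-ift} applies at $x_0$. It provides a local inverse $\Xi$ of $\Theta$, defined on the ball of center $\Theta(x_0)$ and radius
\[
\rho=c\,\Gamma^{-2}=c'\,\ell_*^{-4}\ .
\]
The function $\cF\circ\Xi$ satisfies
\be\label{scaled}
\rho^j\,\|D^j(\cF\circ\Xi)\|\le C_j\qquad\mbox{for all }j\ge1\ .
\ee
Since $\ell_*\le C\log(1/\delta)$, for $\delta$ small the bound $C\delta$ in (\ref{near}) is at most $\rho/8$. Hence
\[
f(y):=\cF\circ\Xi\left(\xi(x_0)+\frac\rho2\,y\right)
\]
is defined on the closed unit ball of $V$, and $\|D^jf\|_\infty\le C_j$ for all $j\ge1$.

\medskip

\noindent{\bf Claim :} {\it There is $\gamma=C\delta/\rho\ge\delta$ with the following property. If $x\in\mathcal X$ and $|\xi(x)-\xi(x_0)|\le\rho/8$, then $y:=2\,(\xi(x)-\xi(x_0))/\rho$ satisfies}
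\[
|f(y)-\cF(x)|\le\gamma\qquad\mbox{and}\qquad|Df(y)|\le\gamma\ .
\]

\noindent{\bf Proof of the claim.} We have $\|\Theta(x)-\Theta(x_0)\|\le3\rho/8$, so (\ref{inv}) gives $\|x-x_0\|\le\Gamma\rho$. Thus $x$ lies in the ball on which lemma~\ref{lm-ift} asserts that $\Theta$ is injective, and $x=\Xi(\Theta(x))$. At the point $\Theta(x)$, the function $\cF\circ\Xi$ therefore takes the value $\cF(x)$, and by (\ref{near}) its differential has norm at most $C\delta/\rho$. The point $\xi(x)$ is at distance at most $C\delta$ from $\Theta(x)$. The claim follows from (\ref{scaled}) with $j=1$ and $j=2$.

\medskip

Let $k\ge1$. For $\delta$ small we have $\gamma\le1$. By the claim and lemma~\ref{lm-yomdin}, the energies of the pairs $x\in\mathcal X$ with $|\xi(x)-\xi(x_0)|\le\rho/8$ are covered by $C_k\,\gamma^{-n/k}$ intervals of length $3\gamma$. They are thus covered by $C_k\,\rho^{-1}\delta^{-n/k}$ intervals of length $\delta$. By (\ref{near}), at most $C\rho^{-n}$ points $x_0$ are needed to account for all of $\mathcal X$. Finally there are at most $\ell_*^J$ choices of $\ell$. The total number of intervals is at most
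\[
C_k\ \ell_*^{\,J+4n+4}\ \delta^{-n/k}\le C_k\ |\log\delta|^{J+4n+4}\ \delta^{-n/k}\ .
\]
The integers $n$ and $J$ do not depend on $k$, so we may take $k>n/\ep$. The finite number of patterns in lemma~\ref{lm-pattern} and the error $K'\delta$ in lemma~\ref{lm-short} only change the constant. This concludes the proof of theorem~\ref{th-sard}.\hfill$\Box$

\subsection{The proof of corollary~\ref{co-spectrum}.}

The condition is necessary by theorem~\ref{th-sard}. For the converse we use the construction of smooth functions with prescribed critical values of Bates and Norton \cite{BN}, which we recall.

Assume that $Y$ has upper Minkowski dimension zero. Let $l_1\ge l_2\ge\cdots$ be the lengths of its gaps, that is, of the bounded components of $\R\setminus Y$. For every $\ep>0$, at most $C_\ep\,\delta^{-\ep}$ gaps are longer than $\delta$. Hence $l_i\le C_k\,i^{-k}$ for all $k$. Place disjoint open intervals $I_i=(y_i,y_i+i^{-2})$ in $[0,2]$, in the same order as the gaps. Let $\beta\ge0$ be smooth, positive exactly on $(0,1)$, with integral $1$. Define $f$ on $[0,2]$ by
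\[
f(0)=\min Y\ ,\qquad f'(y)=\sum_il_i\ i^2\ \beta\big(i^2(y-y_i)\big)\ .
\]
The series converges in every $C^k$. Since $Y$ has measure zero, $f$ maps $[0,2]$ onto $[\min Y,\max Y]$ and $I_i$ onto the $i$-th gap. So every point of $Y$ is a critical value of $f$. All the derivatives of $f$ vanish at $0$ and $2$, so $f$ extends by reflection to a smooth positive function on $\R/4\Z$.

Equip $\cN:=(\R/4\Z)\times S^2$ with the metric $dy^2+(4\pi)^{-1}f(y)\,g_{S^2}$. The map $x\mapsto(y,x)$ has energy $f(y)$, and it is totally geodesic, hence harmonic, when $f'(y)=0$.\hfill$\Box$

\section{Proof of theorem~\ref{th-time} and of the main result theorem~\ref{th-main}.}

\subsection{From almost critical values to integrability in time.}

\begin{Lm}\label{lm-int}
Let $I$ be an interval. Let $\Phi\in C^1(I,[0,A])$ and $\cD\in C^0(I,[0,+\infty))$ satisfy $\Phi'\le-\cD^2/2$. Assume that for every $\ep>0$ and $\delta\in(0,1]$ the set $\Phi(\{\cD\le\delta\})$ has measure at most $C_\ep\,\delta^{1-\ep}$. Then for $1<q\le2$ the integral $\int_I\cD^q$ is bounded in terms of $q$, $A$ and the constants $C_\ep$.\hfill$\Box$
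\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-int}.} Since $\Phi$ is monotone, the change of variables formula gives
\[
\int_{\{\cD\le\delta\}}\cD^2\le2\int_{\{\cD\le\delta\}}|\Phi'|=2\,\big|\Phi(\{\cD\le\delta\})\big|\le2\,C_\ep\,\delta^{1-\ep}\ .
\]
Hence $\int_{\{\delta/2<\cD\le\delta\}}\cD^q\le4\,C_\ep\,\delta^{q-1-\ep}$. We take $\ep=(q-1)/2$ and sum over $\delta=2^{-j}$, $j\ge0$. On $\{\cD>1\}$ we use $\cD^q\le\cD^2$ and $\int_I\cD^2\le2A$.\hfill$\Box$

\medskip

\noindent{\bf Proof of theorem~\ref{th-time} ii).} Take $\Phi(t)=E(u(t))$ and $\cD(t)=\|\tau_h(u(t))\|_{L^2}$. Then $\Phi'=-\cD^2$ and $\Phi(\{\cD\le\delta\})\subset\cE(\La,\delta)$. The conclusion follows from theorem~\ref{th-sard} and lemma~\ref{lm-int}.\hfill$\Box$

\subsection{The Gaussian energy.}

In subsections 5.2 and 5.3 we fix $1<q\le2$, and $u:B_2\times[-1,0)\to\cN$ is a smooth map such that
\be\label{local}
\p_tu=b\,\tau(u)\ ,\qquad b(0)=1\ ,\qquad|\nabla b|+|\nabla^2b|\le10^{-2}\ ,\qquad\sup_t\int_{B_2}e(u(t))\ dx\le\La\ .
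\ee
The constants depend only on $\cN$, $\La$ and $q$. We write $t=-\sigma$ and $\sigma=e^{-s}$, and we introduce
\[
\phi:=\chi^2\,e^{-|x|^2/4\sigma}\ ,\qquad Y:=\frac{x\cdot\nabla u}{2\sigma}\ ,\qquad W:=\tau-Y\ ,\qquad\mu^2:=\int\frac{|x|^2}{4\sigma^2}\,|\nabla u|^2\,\phi\ dx\ .
\]
Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and the scalar product of $L^2(\phi\,dx)$. Note that $\|Y\|\le\mu$. We set
\[
\Phi(s):=\int\phi\,e(u)\ dx+\sigma\qquad\mbox{and}\qquad\cD(s)^2:=\sigma\,\|W\|^2+\sigma\ .
\]
The next lemma is a localized form of Struwe's monotonicity formula \cite{Str2} and of Waldron's weighted Poincar\'e inequality \cite[Lemma 2.1]{Wal}.

\begin{Lm}\label{lm-mono}
There exists $\sigma_0=e^{-s_0}\le1/16$ such that, for $s\ge s_0$,
\be\label{mono}
\frac{d\Phi}{ds}\le-\frac12\,\cD^2\qquad\mbox{and}\qquad\sigma\,\mu^2+\sigma\,\|\tau\|^2\le C\,\cD^2\ .
\ee\hfill$\Box$
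\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-mono}.} On the support of $\nabla\chi$ the Gaussian is at most $e^{-1/4\sigma}$. Hence (\ref{stress}) with $X=\phi\,x/2\sigma$ gives $\langle\tau,Y\rangle=-\mu^2/2+\|Y\|^2+O(\sigma^2)$, that is
\be\label{WY}
\langle W,Y\rangle=-\frac{\mu^2}2+O(\sigma^2)\ .
\ee
Therefore $\mu^2\le2\,\|W\|\,\mu+C\sigma^2$. It follows that
\be\label{mutau}
\mu\le2\,\|W\|+C\sigma\qquad\mbox{and}\qquad\|\tau\|\le3\,\|W\|+C\sigma\ ,
\ee
which proves the second inequality. Next, (\ref{locen}) and (\ref{WY}) give
\[
\frac{d}{dt}\int\phi\,e(u)\ dx=-\frac{\mu^2}{2}-\langle b\,\tau,W\rangle+O(\sigma\|\tau\|)=-\|W\|^2-\langle(b-1)\tau,W\rangle+O(\sigma\|\tau\|+\sigma^2)\ .
\]
Since $|b-1|\le1/50$, by (\ref{mutau}) the right-hand side is at most $-\|W\|^2/2+C\sigma^2$. We choose $\sigma_0$ so that $C\sigma_0^2\le1/2$. The first inequality follows because $dt/ds=\sigma$ and $d\sigma/ds=-\sigma$.\hfill$\Box$

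\begin{Lm}\label{lm-Dq}
We have $\displaystyle\int_{s_0}^{+\infty}\cD^q\ ds\le C$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-Dq}.} Let $s\ge s_0$ be such that $\cD(s)\le\delta$, where $\delta$ is small. Consider $U(y):=u(\sqrt\sigma\,y,-\sigma)$ on $B_4$. By (\ref{mono}),
\[
\int_{B_4}|\tau(U)|^2+|y|^2\,|\nabla U|^2\ dy\le C\,\delta^2\ .
\]
Since $|\phi-{\bf 1}_{B_{\sqrt\sigma}}|\le C\,\sigma^{-1}|x|^2\,\phi$, we also have
\[
\left|\Phi(s)-\int_{B_1}e(U)\ dy\right|\le C\,\sigma\,\mu^2+\sigma\le C\,\delta^2\ .
\]
Lemma~\ref{lm-eps} i), applied on $B_3\setminus B_{1/2}$, gives $p\in\cN$ such that $\|U-p\|_{W^{2,2}(B_2\setminus B_1)}\le C\delta$. For $\delta$ small, the map
\[
\hat U:=\Pi\big(p+\chi\,(U-p)\big)
\]
takes its values in $\cN$. It is equal to $U$ on $B_1$ and to $p$ outside $B_2$, so we can view it as a smooth map on the flat torus $\R^2/8\Z^2$. It satisfies
\[
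\|\tau(\hat U)\|_{L^2}\le C\,\delta\qquad\mbox{and}\qquad|E(\hat U)-\Phi(s)|\le C\,\delta^2\ .
\]
Hence $\Phi(\{\cD\le\delta\})$ lies within distance $C\delta^2$ of the set $\cE(\La+1,C\delta)$ of this torus. By theorem~\ref{th-sard} its measure is at most $C_\ep\,\delta^{1-\ep}$. When $\delta$ is bounded from below the same bound is trivial, because $0\le\Phi\le\La+1$. Lemma~\ref{lm-int} concludes the proof.\hfill$\Box$

\medskip

\noindent{\bf Proof of theorem~\ref{th-time} i).} Take conformal coordinates centered at $p$. After a time translation and a parabolic dilation, $u$ satisfies (\ref{local}) and $T$ becomes $0$. The quotient $\varrho^2/(T-t)$ is invariant under these operations and is at most $2\La$. For $s\ge s_0$ it is at most $C\sigma\mu^2\le C\cD^2$, so the integral is finite by lemma~\ref{lm-Dq}. If the lower limit were positive for some $\gamma\in[1/2,1)$, the integral would diverge for $q=1/\gamma$.\hfill$\Box$

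\subsection{The pointwise estimate of the gradient on dyadic annuli.}

Lemma~\ref{lm-Dq} controls the annulus of radius $r$ at time $-r^2$. We now propagate this information up to time $0$.

\begin{Lm}\label{lm-annuli}
There exist $j_0\in\N$, $\ep_3>0$ and $C>0$ such that, for every $u$ satisfying (\ref{local}), there are numbers $c_j\ge0$, $j\ge j_0$, with $\sum_jc_j^q\le C$ and
\be\label{annuli}
c_j\le\ep_3\quad\Longrightarrow\quad\limsup_{t\uparrow0}\ \sup_{A_j(0)}|\nabla u(t)|\le C\,c_j\,2^j\ .
\ee\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-annuli}.} Let $\zeta(y):=|y|^2\,e^{-\sqrt{1+|y|^2}}$. For $0<r\le\sqrt{\sigma_0}$ we set
\[
\phi_r(x):=\chi^2(x)\,\zeta(x/r)\ ,\qquad M_r(t):=\int\phi_r\,e(u(t))\ dx\ ,\qquad H(r):=\sup_{-r^2\le t<0}M_r(t)\le C\ .
\]
Denote by $\nabla^2_0$ the trace free part of the Hessian. By (\ref{locen}), and (\ref{stress}) with $X=\nabla\phi_r$,
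\[
M_r'=\int-\,b\,\phi_r\,|\tau|^2-(b-1)\,\tau\cdot(\nabla\phi_r\cdot\nabla u)+\sum_{i,j}(\nabla^2_0\phi_r)_{ij}\ \p_iu\cdot\p_ju\ dx\ .
\]
Since $\nabla_0^2|y|^2=0$, we have $|\nabla^2_0\zeta|\le C\zeta$. We also have $|y|\,|\nabla\zeta|\le(2+|y|)\,\zeta$. The derivatives of $\chi$ only occur where $|x|/r\ge1/r$, and there $\zeta$ and $\nabla\zeta$ are exponentially small. Hence on $B_2$
\[
|\nabla_0^2\phi_r|\le C\,(r^{-2}\phi_r+1)\qquad\mbox{and}\qquad|x|^2\,|\nabla\phi_r|^2\le C\,\phi_r\,(r^{-2}\phi_r+1)\ .
\]
Using $|b-1|\le|x|$ and Young's inequality to absorb the terms containing $\tau$, we obtain $M_r'\le C\,r^{-2}M_r+C$. By Gronwall's lemma,
\be\label{gron}
H(r)\le C_2\left(M_r(-r^2)+r^2\right)\ .
\ee
The quotient $\zeta(y)/\zeta(y/2)$ tends to $0$ at infinity. Hence there is $C$ such that
\[
\zeta(y)\le C\,|y|^2\,e^{-|y|^2/4}+\frac{1}{16\,C_2}\,\zeta(y/2)\qquad\mbox{on }\R^2\ .
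\]
We insert this in (\ref{gron}) and use (\ref{mono}) with $\sigma=r^2$. For $r\le r_0:=\sqrt{\sigma_0}/2$ this gives
\[
H(r)\le C\,\cD(-2\log r)^2+\frac1{16}\,H(2r)\ .
\]
Since $1/2<q/2\le1$, it follows that $H(r)^{q/2}\le C\,\cD(-2\log r)^q+H(2r)^{q/2}/4$. We integrate with respect to $dr/r$ over $[r_1,r_0]$, absorb the last term using $H\le C$ on $[r_0,2r_0]$, and let $r_1\to0$. By lemma~\ref{lm-Dq},
\[
\int_0^{r_0}H(r)^{q/2}\ \frac{dr}r\le C\ .
\]
Let $j_0$ be such that $2^{-j_0}\le r_0$. For $j\ge j_0$ we can then choose $\rho_j\in[2^{-j-1},2^{-j}]$ so that the numbers $c_j:=H(\rho_j)^{1/2}$ satisfy $\sum_jc_j^q\le C$.

If $x\in A_j(0)$, the function $\phi_{\rho_j}$ is bounded from below on $B_{\rho_j/4}(x)$ by a positive absolute constant. So the energy of $u(t)$ on this disc is at most $C\,c_j^2$ for all $t\in[-\rho_j^2,0)$. Lemma~\ref{lm-eps} ii) gives (\ref{annuli}).\hfill$\Box$

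\subsection{The proof of the main result theorem~\ref{th-main}.}

The Lorentz spaces increase with $q$, so we may assume $q\le2$. Let $t_1\in[t_0,T)$. We cover $\overline\Omega$ by finitely many small coordinate discs, chosen independently of $u$ and $t_1$. For each of them we translate $t_1$ to $0$ and perform a parabolic dilation. We are reduced to bounding $\|\nabla u(0)\|_{L^{2,q}(B_1)}$ for a smooth solution of $\p_tu=b\,\tau(u)$ on $B_4\times[-4,0]$, with energy at most $\La$, where $b(0)=1$ and $|\nabla b|+|\nabla^2b|\le10^{-3}$.

\medskip

\noindent{\bf Claim :} {\it There exists a set $F\subset B_1$ with at most $C$ elements such that}
\be\label{weak}
|\nabla u(x,0)|\le C+\frac{C}{\dist(x,F)}\qquad\mbox{for }x\in B_1\ .
\ee

\noindent{\bf Proof of the claim.} By (\ref{locen}), applied to the square of a cut-off function, the measure
\[
{\mathfrak m}:=\left(e(u(0))+\int_{-1}^0|\tau(u(t))|^2\ dt\right)dx
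\]
has mass at most $C$ on $B_2$. For $x\in B_1$ let $r(x)$ be the largest $r\le1/4$ such that $\int_{B_r(x)}|\nabla u(t)|^2\le\ep_0$ for all $t\in[-r^2,0]$. Since $u$ is smooth up to time $0$, we have $\inf r>0$. By lemma~\ref{lm-eps} ii),
\be\label{regscale}
|\nabla u(x,0)|\le C/r(x)\ .
\ee
Suppose that $r:=r(x)<1/4$. Then $\int_{B_r(x)}|\nabla u(t)|^2=\ep_0$ for some $t\in[-r^2,0]$. We integrate (\ref{locen}) from $t$ to $0$ with $\phi=\chi((\cdot-x)/r)$ and use the Cauchy--Schwarz inequality. This gives
\[
\frac{\ep_0}2\le C\,{\mathfrak m}(B_{2r}(x))+C\,\sqrt{\La\ {\mathfrak m}(B_{2r}(x))}\ ,
\]
so that ${\mathfrak m}(B_{2r}(x))\ge c>0$. Apply lemma~\ref{lm-select} to these discs $B_{2r(x)}(x)$, and let $F$ be the set of centers of the selected ones. For every $x\in B_1$, either $r(x)=1/4$ or $\dist(x,F)\le6\,r(x)$. Together with (\ref{regscale}) this proves the claim.

\medskip

For each $z\in F$ the map $(x,t)\mapsto u(z+x,t/b(z))$ satisfies (\ref{local}). Let $c_j(z)$ be the numbers given by lemma~\ref{lm-annuli} for this map.

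Let $x\in B_1\setminus F$. If $\dist(x,F)\ge2^{-j_0}$, then (\ref{weak}) gives $|\nabla u(x,0)|\le C$. Otherwise $x\in A_j(z)$ for some $j\ge j_0$, where $z$ is a point of $F$ closest to $x$. If $c_j(z)\le\ep_3$, then (\ref{annuli}) gives $|\nabla u(x,0)|\le C\,c_j(z)\,2^j$. If $c_j(z)>\ep_3$, then (\ref{weak}) gives $|\nabla u(x,0)|\le C\,2^j\le C\,\ep_3^{-1}c_j(z)\,2^j$. In all cases
\[
|\nabla u(\cdot,0)|\le C+C\,\sum_{z\in F}\ \sum_{j\ge j_0}c_j(z)\ 2^j\ {\bf 1}_{A_j(z)}\qquad\mbox{on }B_1\setminus F\ .
\]
Since $\#F\le C$ and $\sum_jc_j(z)^q\le C$, inequality (\ref{lorentz}) gives $\|\nabla u(0)\|_{L^{2,q}(B_1)}\le C$. This proves (\ref{main}).

If $T<\infty$, then $du(t)\to du(T)$ almost everywhere, and the bound passes to $u(T)$ by Fatou's lemma. This concludes the proof of theorem~\ref{th-main}.\hfill$\Box$

\appendix
\section*{Appendices}

\section{The decay of the gradient in the necks}

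Estimates of the following kind go back to \cite{QT,LW}. We include a proof of the version used above. We write $Z_j:=[j,j+1]\times S^1$ and $\fd(s):=\min\{s,\ell-s\}$.

\begin{Lm}\label{lm-neck}
There exists $\ep_1>0$, depending only on $\cN$, with the following property. Let $\ell$ be a positive integer, let $A>0$, and let $v:[-1,\ell+1]\times S^1\to\cN$ be a smooth map with $\int|\nabla v|^2\le A$. Assume that for all $j$ and $s$
\[
\int_{Z_j}|\nabla v|^2\le\ep_1\ ,\qquad\|\tau(v)\|_{L^2(Z_j)}\le A\,e^{-j}\ ,\qquad\left|\int_{\{s\}\times S^1}|\p_sv|^2-|\p_\theta v|^2\ d\theta\right|\le A\,e^{-s}\ .
\]
Then $\|\nabla v\|_{W^{1,2}(Z_j)}\le C_A\,e^{-\fd(Z_j)/4}$ for $0\le j\le\ell-1$, where $C_A$ is independent of $\ell$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-neck}.} Unless otherwise indicated, integrals and norms are taken over $[0,\ell]\times S^1$. Let $I:=\int e^{\fd/2}|\nabla v|^2$ and $Z_j^*:=Z_{j-1}\cup Z_j\cup Z_{j+1}$. For $\ep_1$ small, lemma~\ref{lm-eps} i) gives
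\be\label{A1}
\|\nabla v\|_{W^{1,2}(Z_j)}\le C\,\|\nabla v\|_{L^2(Z_j^*)}+C_A\,e^{-j}\ .
\ee
By (\ref{tension}) and Ladyzhenskaya's inequality,
\[
\|\Delta v\|_{L^2(Z_j)}\le A\,e^{-j}+C\,\|\nabla v\|_{L^2(Z_j)}\|\nabla v\|_{W^{1,2}(Z_j)}\le C_A\,e^{-j}+C\,\sqrt{\ep_1}\ \|\nabla v\|_{L^2(Z_j^*)}\ .
\]
Therefore $\int e^{\fd/2}|\Delta v|^2\le C_A+C\,\ep_1I$.

Let $w$ be the difference between $v$ and its average on each circle. Let $\psi:=e^{\fd/4}-1$, which vanishes at both ends and satisfies $|\psi'|=(\psi+1)/4$. Set $X:=\|\psi\nabla w\|_{L^2}$. Wirtinger's inequality gives $\|\psi w\|_{L^2}\le X$ and $\|w\|_{L^2}\le\sqrt A$. Hence
\[
X^2=-\int\psi^2\,w\cdot\Delta v-2\int\psi\,\psi'\,w\cdot\p_sw\le X\,\|\psi\Delta v\|_{L^2}+\frac X2\,(X+\sqrt A)\ ,
\]
so that $X^2\le C_A+C\,\ep_1I$. Since $\p_\theta v=\p_\theta w$, the last hypothesis now gives
\[
I\le2\int e^{\fd/2}\,|\p_\theta v|^2+2A\le4X^2+6A\le C_A+C\,\ep_1I\ .
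\]
The constant $C$ depends only on $\cN$. For $\ep_1$ small we get $I\le C_A$, and (\ref{A1}) concludes the proof.\hfill$\Box$

\section{Almost critical values in finite dimension}

We use the following theorem of Yomdin (\cite{Yom}, see also \cite[Chapter 1]{YC}). {\it Let $p$ be a polynomial of degree at most $k$ on $\R^n$, let $B$ be a ball of radius $r$ and let $\gamma>0$. Then the set $\{p(y)\,;\ y\in B,\ |Dp(y)|\le\gamma\}$ can be covered by $C(n,k)$ intervals of length $\gamma\,r$.} The next consequence is also contained in \cite{Yom}.

\begin{Lm}\label{lm-yomdin}
Let $f$ be a smooth function on the closed unit ball of $\R^n$ with $\|D^{k+1}f\|_\infty\le A$, where $k\ge1$. For $0<\gamma\le1$, the set $\{f(y)\,;\ |Df(y)|\le\gamma\}$ can be covered by $C(n,k,A)\,\gamma^{-n/k}$ intervals of length $\gamma$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-yomdin}.} Cover the unit ball by $C\,r^{-n}$ balls of radius $r=\gamma^{1/k}$ centered in it. On each of them, the Taylor polynomial $p$ of degree $k$ at the center satisfies $|f-p|+|Df-Dp|\le C\gamma$. So if $|Df(y)|\le\gamma$, then $|Dp(y)|\le C\gamma$ and $f(y)$ is within $C\gamma$ of $p(y)$. We apply Yomdin's theorem to each $p$.\hfill$\Box$

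\section{A quantitative inverse function lemma}

\begin{Lm}\label{lm-ift}
Let $\Theta$ be a smooth map between Banach spaces, defined on the unit ball centered at $x_0$, with $\|D^j\Theta\|\le C_j$ for $j\ge1$ and $C_2\ge1$. Assume that $D\Theta(x_0)$ is invertible and that $\|D\Theta(x_0)^{-1}\|\le\Gamma$, where $\Gamma\ge1$. Let $\rho:=(4\,C_2\,\Gamma^2)^{-1}$. Then $\Theta$ is injective on the open ball $B(x_0,2\Gamma\rho)$. It has a smooth inverse $\Xi$, defined on $B(\Theta(x_0),\rho)$ with values in that ball, and
\[
\rho^j\,\|D^j\Xi\|\le C'_j\qquad\mbox{for }j\ge1\ ,
\]
where the $C'_j$ depend only on the $C_i$.\hfill$\Box$
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lm-ift}.} On $B(x_0,2\Gamma\rho)$ we have $\|D\Theta(x_0)^{-1}D\Theta-\mbox{Id}\|\le1/2$. Hence $\Theta$ is injective there and $\|D\Theta^{-1}\|\le2\Gamma$. By the contraction principle, the image of this ball contains $B(\Theta(x_0),\rho)$.

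For $j\ge2$, differentiate $\Theta\circ\Xi=\mbox{Id}$ a total of $j$ times. This expresses $D^j\Xi$ as $D\Theta^{-1}$ applied to a sum of terms $D^i\Theta(D^{j_1}\Xi,\ldots,D^{j_i}\Xi)$, with $i\ge2$ and $j_1+\cdots+j_i=j$. By induction $\|D^j\Xi\|\le C''_j\,\Gamma^{2j-1}$, which gives the result.\hfill$\Box$

\end{document}
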